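\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{thmi}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cE}{\mathcal E}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\amb}{\mathrm{amb}}
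\newcommand{\van}{\mathrm{van}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\hX}{\widehat X}

\begin{document}

\title{Hamiltonian circle actions on ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an obstruction to Hamiltonian circle actions in terms of the non-equivariant quantum connection. We use it to prove that a smooth ample divisor divisible by an integer $d\geq 3$, in an arbitrary smooth projective variety, has no Hamiltonian circle action for the symplectic form of its polarisation. Quadrics show that the bound on $d$ is sharp.
\end{abstract}

\maketitle

\section*{Introduction}

Which projective manifolds admit a Hamiltonian circle action? In complex dimension $2$ the answer follows from Karshon's classification \cite{karshon}. In higher dimension the action need not preserve any K\"ahler structure \cite{tolman}, so results on automorphism groups such as \cite{MM} do not apply. The main general obstruction is due to McDuff \cite{mcduff-uni}: the manifold must be uniruled. Among uniruled manifolds, the test case has been that of complete intersections in projective space. Dessai and Wiemeler \cite{DW} settled it in complex dimension $3$, even for smooth actions. Lindsay \cite{lindsay1,lindsay2} obtained restrictions in complex dimension $4$, and in complex dimension $4k$ under assumptions on the fixed locus.

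In this paper we consider ample divisors in an arbitrary smooth projective variety. We make no assumption on the dimension, the Picard number, the canonical class or the fixed locus.

We start with a general obstruction. Let $(X,\omega)$ be a closed symplectic manifold such that $h=[\omega]$ is integral. Let $\star$ be the big quantum product along a formal curve $\tau(q)$, set $\theta=q\,d/dq$ and $\xi=h+\theta\tau$, and let $\nabla=z\theta+\xi\star$ be the quantum connection. We say that $X$ is \emph{of type $\alpha$} if, for some $\tau$, the generalised kernel of $\xi\star$ is a local algebra and there is a basis contained in the image of $\nabla-(\alpha+j)z$ for all integers $j\geq0$ (see Definition \ref{def-type} for the coefficient rings). Our first result is the following (see Theorem \ref{thm-obstruction}).

\begin{thmi}\label{main1}
If $X$ is of type $\alpha$ with $0<\alpha<\frac12$, then every Hamiltonian circle action on $X$ is trivial.
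\end{thmi}

We then study the quantum cohomology of ample divisors, including the classes which do not come from the ambient variety (see Theorem \ref{thm-type}).

\begin{thmi}\label{main2}
Let $W$ be a smooth complex projective variety with $\dim W\geq 2$, let $H$ be an ample line bundle on $W$ and let $X\in|dH|$ be smooth with $d\geq3$. Then $X$, polarised by $H$, is of type $\frac1d$.
\end{thmi}

Together these give our main result (see Theorem \ref{thm-main}).

\begin{thmi}\label{main3}
Let $X$ be as in Theorem \ref{main2}. Let $\omega$ be a symplectic form on $X$ which is deformation equivalent to a K\"ahler form and whose class is a positive multiple of $c_1(H)|_X$. Then $(X,\omega)$ has no non trivial Hamiltonian circle action.
\end{thmi}

Hyperplanes and quadrics in projective space have circle actions. The theorem therefore determines exactly the integers $d$ for which a smooth ample divisor divisible by $d$ can have one. It applies for example to all complete intersections in rational homogeneous spaces of Picard number $1$ with at least one equation of degree $\geq 3$ (see Corollary \ref{cor-ci}). It also has an algebraic consequence (see Corollary \ref{cor-alg}).

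\begin{thmi}\label{main4}
Let $X$ be as in Theorem \ref{main2}. No smooth polarised deformation of $(X,H|_X)$ has a non trivial action of $\C^*$.
\end{thmi}

We do not classify the divisors with $d\leq 2$ having a circle action. We also say nothing about symplectic forms other than those of Theorem \ref{main3}, whereas the results of \cite{DW,lindsay1,lindsay2} only involve the diffeomorphism type of the complete intersection.

Let us indicate where the tools come from. The use of the invertibility of Seidel's element \cite{seidel} against circle actions goes back to \cite{MT,mcduff-uni}. We need its equivariant version, the shift operator of \cite{BMO,iritani-shift,LJ}. The model for the proof of Theorem \ref{main1} is the classical fact that a hypergeometric equation is reducible when an exponent at $0$ and an exponent at $\infty$ agree modulo $\Z$ \cite{BH,katz}. Our connections are only formal, and we replace the Euler characteristic formula of the algebraic theory by an index in the sense of Robba \cite{robba}. Theorem \ref{main2} relies on the quantum Lefschetz theorem of Coates and Givental \cite{CG}. For complete intersections in projective space, quantum products of primitive classes were computed in \cite{beauville,hu}. Our computation of these products is a residual intersection argument close to that of Gathmann \cite{gathmann}.

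\setcounter{tocdepth}{1}
\tableofcontents

\section{Quantum cohomology and shift operators}\label{sec-qh}

In this section $(X,\omega)$ is a closed connected symplectic manifold such that $h=[\omega]$ is integral. We write $\HH(X)$ for the even part of $H^*(X,\C)$ and $(\ ,\ )$ for the Poincar\'e pairing. Throughout the paper we set
$$\theta=q\frac{d}{dq},\qquad F=\C((q)),\qquad \kk=\C((z)),\qquad B=\C[[q]]((z)),\qquad E=F((z)).$$
Thus $B=\C[[q,z]][z^{-1}]$: the order of the pole in $z$ of an element of $B$ is bounded independently of the power of $q$.

\subsection{Reminders}\label{sub-rem}

We use the following standard facts on genus $0$ Gromov-Witten invariants.
\begin{itemize}
\item[(a)] They are defined for all closed symplectic manifolds, are invariant under deformation and satisfy the unit, divisor and associativity axioms \cite{FO,LT1}. For projective manifolds they agree with the algebraic ones \cite{LT2,siebert}.
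\item[(b)] For a Hamiltonian action of a torus $T$, they have an equivariant refinement with values in $H^*_T(\pt)$ satisfying the same axioms \cite{lu,chen-li,hirschi}.
\item[(c)] For a Hamiltonian fibration over $\PP^1$, an invariant in a fibre class having one insertion pushed forward from a fibre is the corresponding invariant of this fibre. The same holds equivariantly for a $T$-stable fibre (see \cite{mcduff-fib,LO} and the localisation formula \cite{chen-li,hirschi}).
\item[(d)] For such a fibration, the Seidel map, defined by the two-point invariants in section classes with insertions from two fibres, is invertible \cite{seidel,mcduff-fib}.
\end{itemize}

Let $\tau\in q\HH(X)[[q]]$. The \textbf{quantum product at $\tau$} is defined by
$$(a\star b,c)=\sum_{\gamma\in H_2(X,\Z)}\sum_{k\geq0}\frac{q^{h\cdot\gamma}}{k!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,k+3,\gamma}.$$
We write $Q$ for the commutative $F$-algebra $(\HH(X)\otimes F,\star)$ and we set
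$$\xi=h+\theta\tau,\qquad\nabla=z\theta+\xi\star{}.$$
There is a unique decomposition of algebras $Q=Q_0\times Q_1$ such that $\xi$ is nilpotent in $Q_0$ and invertible in $Q_1$.

\subsection{The equivariant connection}\label{sub-equiv}

Assume that $S^1$ acts on $X$ in a Hamiltonian way and write $H^*_{S^1}(\pt,\C)=\C[\lambda]$. The class $h$ lifts to an integral equivariant class. The restriction of this lift to a fixed point is $b\lambda$ with $b\in\Z$. We call these integers $b$ the \textbf{levels}. Up to sign they are the critical values of a moment map, so a non trivial action has at least two levels.

The equivariant cohomology of $X$ is free over $\C[\lambda]$ \cite{kirwan}. We identify its even part with $\HH(X)[\lambda]$ by a graded splitting which maps $h$ to the chosen lift. Let $A_a(\lambda)$ be the equivariant quantum multiplication at $\tau$ by $a\in\HH(X)[[q]]$, and set
$$A(\lambda)=A_\xi(\lambda)\in\End(\HH(X))[\lambda][[q]].$$
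We have $A(0)=\xi\star{}$. The operator $A(\lambda)$ is self-adjoint for the equivariant Poincar\'e pairing, which is perfect over $\C[\lambda]$. By localisation, the eigenvalues of $A(\lambda)|_{q=0}$ are the $b\lambda$ where $b$ runs over the levels.

\subsection{Shift operator}

The next result is proved in \cite{iritani-shift} for algebraic actions; see \cite{LJ} for monotone manifolds and $\tau=0$. We include a proof using only the facts of Subsection \ref{sub-rem}.

\begin{prop}\label{prop-shift}
There exists $S\in\End(\HH(X))[\lambda,z]((q))$ with the following properties.

1. We have $z\theta S+A(\lambda+z)S-SA(\lambda)=0$.

2. The operator $\bar S=S|_{\lambda=z=0}$ is the multiplication by a unit of $Q$.

3. We have $\det S=cq^m(1+qu)$ with $m\in\Z$, $u\in\C[\lambda,z][[q]]$, $c\in\C[\lambda,z]$ and $c(0,0)\neq0$.
\end{prop}

\begin{proof}
Let $\hX=S^3\times_{S^1}X\to\PP^1$ be the fibration associated with the Hopf bundle. The torus $T=(S^1)^2$ acts on $S^3\subset\C^2$ and therefore on $\hX$. Denote its two characters by $\lambda$ and $\lambda+z$. Then $T$ acts on the fibres $X_0$ and $X_\infty$ through $\lambda$ and $\lambda+z$ respectively, and on the normal bundle of $X_0$ through $z$. The projection $S^3\times X\to X$ induces a map $a\mapsto\hat a$ from $H^*_{S^1}(X)$ to $H^*_T(\hX)$. Let $j_*$ be the push-forward from $X_0$, let $\rho$ be the restriction to $X_\infty$ and let $x=j_*1$. Cup product with $x$ satisfies
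\begin{equation}\label{eq-x}
x\circ j_*=zj_*\qquad\text{and}\qquad\rho\circ x=0.
\end{equation}

For $r$ large, $\hat h+rx$ is the class of an invariant symplectic form on $\hX$. Consider the equivariant quantum product of $\hX$ at $\hat\tau$, in which a class $\gamma$ is weighted by $q^{\hat h\cdot\gamma}y^{x\cdot\gamma}$. Since the projection to $\PP^1$ can be made holomorphic, only non negative powers of $y$ occur and the coefficient of $y^0$ counts curves in the fibres. By Gromov compactness, the coefficient of each power of $y$ is a Laurent series in $q$. Write
$$\hat a\star{}=C_a+yC'_a+O(y^2)\qquad\text{and}\qquad x\star{}=x+yU+O(y^2),$$
where the second formula uses the divisor axiom. We define $S=\rho Uj_*$.

By (c) we have $C_aj_*=j_*A_a(\lambda)$ and $\rho C_a=A_a(\lambda+z)\rho$. The operators $x\star{}$ and $\hat a\star{}$ commute, so $[x,C'_a]+[U,C_a]=0$. Composing with $\rho$ and $j_*$ and using \eqref{eq-x}, we get
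\begin{equation}\label{eq-inter}
z\,\rho C'_aj_*=SA_a(\lambda)-A_a(\lambda+z)S.
\end{equation}
The divisor axiom gives $C'_\xi=\theta U$, and 1 follows. Formula \eqref{eq-inter} also shows that $\bar S$ is $Q$-linear, hence is the multiplication by an element of $Q$.

Replace $\tau$ by $t\tau$. We then have $\partial_tU=C'_\tau$, and \eqref{eq-inter} gives
$$\partial_t\det S=g\det S\quad\text{with}\quad g=z^{-1}\tr\big(A_\tau(\lambda)-A_\tau(\lambda+z)\big)\in q\C[t,\lambda,z][[q]].$$
Thus $\det S|_{t=1}=\exp(\int_0^1g\,dt)\det S|_{t=0}$. For $t=0$ the operator $\bar S$ is the Seidel map, so 2 follows from (d).

In the same way 1 gives $\theta\det S=g'\det S$ with $g'\in\C[\lambda,z][[q]]$. If $cq^m$ is the lowest term of $\det S$, then $g'=m+\sum_{k\geq1}g'_kq^k$ and $\det S=cq^m\exp(\sum_{k\geq1}g'_kq^k/k)$. By 2 we have $c(0,0)\neq0$.
\end{proof}

\section{Index of differential operators}\label{sec-index}

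In this section we prove what we need on the generalised index of a differential operator. The notion is due to Robba \cite{robba} in the $p$-adic setting. Over $\C((z))$ it reduces to the formal index of Malgrange \cite{malgrange}.

\subsection{Toeplitz operators}

With the $z$-adic norm, $B$ and $E$ are Banach spaces over $\kk$, the operator $\theta$ is bounded and $B[q^{-1}]$ is dense in $E$. We call an operator \emph{compact} if it is a norm limit of bounded operators of finite rank, and \emph{Fredholm} if it is bounded and invertible modulo compact operators.

If $C$ is compact, then $1+C$ is the sum of an invertible operator and an operator of finite rank, so it has index $0$. It follows that a Fredholm operator has finite dimensional kernel and cokernel, that its index $\dim\Ker-\dim\operatorname{Coker}$ only depends on its class modulo compact operators, and that the index is additive under composition. The image of a Fredholm operator is closed by the open mapping theorem.

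Let $\pi:E\to B$ be the projection deleting the negative powers of $q$. For an $N\times N$ matrix $L$ with entries in the ring $E[\theta]$ of differential operators, set $T(L)=\pi L|_{B^N}$. The operator $(1-\pi)L|_{B^N}$ is compact, because it has finite rank when the coefficients of $L$ lie in $B[q^{-1}]$. Therefore
\begin{equation}\label{eq-toeplitz}
T(LL')\equiv T(L)T(L')\quad\text{modulo compact operators.}
\end{equation}

For $a\in E\setminus\{0\}$, set $v(a)=(\mu,\nu)$, where $\mu$ is the order of $a$ in $z$ and $\nu$ is the order in $q$ of the coefficient of $z^\mu$. For the lexicographic order, $v$ is a valuation and $v(\theta a)\geq v(a)$. For $P=\sum_i a_i\theta^i$, set $v(P)=\min_iv(a_i)$. One gets the same value by writing the coefficients on the right of the powers of $\theta$, or by replacing $\theta$ with $\theta-\beta$ for $\beta\in\C$.

\begin{lemma}\label{lem-scalar}
Let $P\in E[\theta]$ be non zero with $v(P)=(\mu,\nu)$. Then $P$ is Fredholm of index $0$ on $E$, and $T(P)$ is Fredholm of index $-\nu$ on $B$.
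\end{lemma}

\begin{proof}
Write $P=z^\mu q^\nu(P_0+qP_1+zP_2)$ with $P_0\in\C[\theta]$ non zero, $P_1\in\C[[q]][\theta]$ and $P_2\in F[[z]][\theta]$. Let $\Pi$ be the projection on the span of the finitely many monomials $q^m$ with $P_0(m)=0$. The operator $P_0+\Pi+qP_1$ is triangular with non zero diagonal entries, hence bijective on $\C[[q]]$ and on $F$. It therefore defines bijective isometries of $B$ and of $E$. These remain invertible after adding $zT(P_2)$ and $zP_2$ respectively. Since $\Pi$ has finite rank, the last factor of $P$ has index $0$ in both cases. Finally $z^\mu q^\nu$ is invertible on $E$ and $T(z^\mu q^\nu)$ has index $-\nu$.
\end{proof}

\subsection{Families of connections}

\begin{prop}\label{prop-index}
Let $C(s)$ be an $N\times N$ matrix with entries in $F[s]((z))$. For $s,\beta\in\C$, let $L=\theta+C(s)-\beta$.

1. The operator $L$ is Fredholm of index $0$ on $E^N$.

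2. The operator $T(L)$ is Fredholm on $B^N$. Its index does not change when $L$ is conjugated by an element of $\GL_N(E)$.

3. This index does not depend on $\beta$, and it is constant for $s$ outside a finite set.
\end{prop}

\begin{proof}
For $g\in\GL_N(E)$, the operators $T(g)$ and $T(g^{-1})$ are inverse to each other modulo compact operators by \eqref{eq-toeplitz}. Conjugation thus affects neither the Fredholm property nor the index.

Let $D=\theta+C(s)$. By the cyclic vector lemma \cite[II.1.3]{deligne} there is $e\in E^N$ such that $(D^ie)_{0\leq i<N}$ is a basis. Write $\sum_{i=0}^Np_iD^ie=0$ with $p_N=1$. In this basis
$$(Lf)_i=(\theta-\beta)f_i+f_{i-1}-p_if_{N-1},$$
where $f_{-1}=0$. Hence $\sum_i(\beta-\theta)^i(Lf)_i=-Pf_{N-1}$ with $P=\sum_{i=0}^N(\beta-\theta)^i\circ p_i$. After this unipotent row operation and a permutation of the rows, $L$ is triangular with diagonal entries $1,\dots,1,-P$. Lemma \ref{lem-scalar} gives 1 and 2. It also shows that the index of $T(L)$ only depends on $\min_iv(p_i)$, so not on $\beta$.

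Now choose $e$ cyclic for $s=0$ and let $s$ vary. By Cramer's rule $p_i=w_i(s)/w_N(s)$ with $w_i\in F[s]((z))$ and $w_N\neq0$, and $e$ is cyclic whenever $w_N(s)\neq0$. For a non zero $w\in F[s]((z))$, the value $v(w(s))$ is constant outside the roots of one non zero polynomial in $s$. This proves 3.
\end{proof}

\section{An obstruction to circle actions}\label{sec-obs}

In this section we prove Theorem \ref{main1}. We keep the notation of Section \ref{sec-qh} and set $V_B=\HH(X)\otimes B$ and $V_E=\HH(X)\otimes E$.

\subsection{Manifolds of type $\alpha$}

\begin{defn}\label{def-type}
Let $\alpha$ be a real number. The manifold $X$ is \textbf{of type $\alpha$} if there exists $\tau\in q\HH(X)[[q]]$ such that the following two conditions hold.
\begin{itemize}
\item[(L)] The algebra $Q_0$ is local with residue field $F$.
\item[(D)] There is a basis $(e_i)$ of $\HH(X)[[q,z]]$ over $\C[[q,z]]$ such that $e_i$ belongs to $(\nabla-(\alpha+j)z)V_B$ for all $i$ and all integers $j\geq0$.
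\end{itemize}
\end{defn}

\begin{thm}\label{thm-obstruction}
If $X$ is of type $\alpha$ with $0<\alpha<\frac12$, then every Hamiltonian circle action on $X$ is trivial.
\end{thm}

In the rest of this section we fix such $\alpha$ and $\tau$, and we assume that $X$ has a non trivial Hamiltonian circle action.

\subsection{Normalisation}

By (L) and Proposition \ref{prop-shift}.2, the operator $\bar S$ has a unique eigenvalue $\sigma\in F^\times$ on $Q_0$. We replace
$$S\ \text{ by }\ \sigma^{-1}S\qquad\text{and}\qquad A(\lambda)\ \text{ by }\ A(\lambda)+\lambda\,\frac{\theta\sigma}{\sigma},$$
and we add the order of $\sigma$ to all the levels. The properties of $A$ listed in Subsection \ref{sub-equiv} and Proposition \ref{prop-shift} still hold. In addition \emph{$\bar S$ is now unipotent on $Q_0$}.

For $s,\beta\in\C$ we set
$$L_{s,\beta}=z\theta+A(sz)-\beta z\qquad\text{and}\qquad S(s)=S|_{\lambda=sz}.$$
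Note that $L_{0,\beta}=\nabla-\beta z$. The matrices $A(sz)$ and $S(s)$ have entries in $F[s][[z]]$ and reduce modulo $z$ to $\xi\star{}$ and $\bar S$. By Proposition \ref{prop-shift}, for each $s\in\C$ the matrix $S(s)$ is invertible over $\C[[q,z]][q^{-1}]$ and
\begin{equation}\label{eq-shift}
L_{s+1,\beta}\circ S(s)=S(s)\circ L_{s,\beta}.
\end{equation}
We write $\bar f$ for the reduction of $f\in\HH(X)\otimes F[[z]]$ modulo $z$. If $L_{s,\beta}f=0$, then $\xi\star\bar f=0$, so $\bar f\in Q_0$.

\begin{lemma}\label{lem-K}
The operator $L_{s,\beta}:V_B\to V_B$ is Fredholm and its index depends neither on $s$ nor on $\beta$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-index} to $z^{-1}L_{s,\beta}$. The index is independent of $\beta$ and constant for $s$ outside a finite set. By \eqref{eq-shift} it is invariant under $s\mapsto s+1$, so it is constant.
\end{proof}

We denote this index by $-K$.

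\subsection{Formal solutions}

Let $N(s)$ be the kernel of $L_{s,\alpha}$ on $V_E$. It is a vector space over $\kk$.

\begin{lemma}\label{lem-zero}
We have $\dim N(0)\geq K$.
\end{lemma}

\begin{proof}
Let $L=L_{0,\alpha}$. It acts on $q^mV_B/q^{m+1}V_B$ by $h+(m-\alpha)z$, which is invertible because $h$ is nilpotent and $\alpha\notin\Z$. Thus $L$ is injective on $V_B$ and bijective on $V_B[q^{-1}]/V_B$. Its cokernels on $V_B$ and on $V_B[q^{-1}]$ are therefore equal and have dimension $K$.

Let $\ell$ be a linear form on $V_B[q^{-1}]$ vanishing on the image of $L$. Its restriction to $V_B$ is continuous, since $LV_B$ is closed of finite codimension. We have $L\circ q^{-j}=q^{-j}L_{0,\alpha+j}$, so (D) gives $\ell(q^{-j}e_i)=0$ for $j\geq0$. Hence, for $f_i\in B[q^{-1}]$,
$$\ell\Big(\sum_if_ie_i\Big)=\ell\Big(\sum_i\pi(f_i)e_i\Big).$$
The right hand side defines a continuous extension of $\ell$ to $V_E$. By density it vanishes on $LV_E$. The cokernel of $L$ on $V_E$ thus has dimension at least $K$, and we conclude by Proposition \ref{prop-index}.1.
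\end{proof}

\begin{lemma}\label{lem-interp}
We have $\dim N(s)\geq K$ for all $s\in\C$.
\end{lemma}

\begin{proof}
Let $f\in N(0)$ have coefficients in $F[[z]]$. For an integer $j\geq0$, set
$$f_j=S(j-1)\cdots S(0)f=\sum_{k\geq0}c_k(j)z^k\qquad\text{with }c_k(j)\in Q.$$
By \eqref{eq-shift} we have $L_{j,\alpha}f_j=0$.

We show by induction on $k$ that $c_k(j)$ is a polynomial in $j$. The coefficient of $z^k$ in $L_{j,\alpha}f_j=0$ shows that $\xi\star c_k(j)$ is polynomial. Hence so is the component of $c_k(j)$ in $Q_1$. The coefficient of $z^k$ in $f_{j+1}=S(j)f_j$ shows that $c_k(j+1)-\bar Sc_k(j)$ is polynomial. As $\bar S$ preserves $Q_0$ and $Q_1$ and is unipotent on $Q_0$, the component of $c_k(j)$ in $Q_0$ is polynomial too.

We may therefore define $f_s=\sum_kc_k(s)z^k$ for all $s\in\C$. Each coefficient of $L_{s,\alpha}f_s$ is a polynomial in $s$ vanishing at the non negative integers, so $f_s\in N(s)$. The map $f\mapsto f_s$ is $\C[[z]]$-linear and $\bar f_s=(\bar S|_{Q_0})^s\bar f$. It is therefore injective, and the result follows from Lemma \ref{lem-zero}.
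\end{proof}

\subsection{The extremal level}

Let $a$ be a level of maximal absolute value. We have $a\neq0$ because there are at least two levels. Set $s_0=\alpha/a$. Every level $b$ satisfies $|bs_0|\leq\alpha$. Since $\alpha<\frac12$, we get
\begin{equation}\label{eq-res}
bs_0\equiv\alpha\pmod\Z\quad\Longleftrightarrow\quad b=a.
\end{equation}

\begin{lemma}\label{lem-inj}
The operators $L_{s_0,\alpha}$ and $L_{-s_0,-\alpha}$ are injective on $V_B$.
\end{lemma}

\begin{proof}
Let $(s,\beta)=\pm(s_0,\alpha)$ and let $f\in V_B$ be non zero with $L_{s,\beta}f=0$. Multiplying by a power of $z$, we may assume that $f\in\HH(X)[[q,z]]$ and $\bar f\neq0$. Define $f_j$ for all $j\in\Z$ by $f_0=f$ and $f_{j+1}=S(s+j)f_j$. Then $f_j$ has coefficients in $\C[[q,z]][q^{-1}]$ and $L_{s+j,\beta}f_j=0$. Let $m_j$ be the lowest exponent of $q$ in $f_j$.

The coefficient of $q^{m_j}$ in $f_j$ is an eigenvector of $A((s+j)z)|_{q=0}$ with eigenvalue $(\beta-m_j)z$. Thus $\beta-m_j=b(s+j)$ for some level $b$. Levels are integers, so $b=a$ by \eqref{eq-res}. We get $m_j=-aj$, which is not bounded above.

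On the other hand $m_j$ is at most the order in $q$ of $\bar f_j$, and $\bar f=\bar S^{-j}\bar f_j$ with $\bar f_j\in Q_0$. On $Q_0$ the operator $\bar S^{-j}$ is a polynomial in $j$, so the order of its pole in $q$ is bounded independently of $j$. The order of $\bar f_j$ is therefore bounded above, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-obstruction}]
Let $L=L_{-s_0,-\alpha}$. By Lemmas \ref{lem-K} and \ref{lem-inj}, the linear forms on $V_B$ vanishing on $LV_B$ form a space of dimension $K$. We construct such forms in two ways.

First, $-\alpha z=-as_0z$ is an eigenvalue of $A(-s_0z)|_{q=0}$, so $L$ is not surjective on $V_B/qV_B$. There is thus a non zero form $\ell_0$ vanishing on $LV_B+qV_B$.

Second, let $g\in N(s_0)$ and let $g^*$ be obtained from $g$ by changing $z$ into $-z$. Then $(-z\theta+A(-s_0z)+\alpha z)g^*=0$. Use the equivariant Poincar\'e pairing at $\lambda=-s_0z$. Since $A$ is self-adjoint, we have
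$$(g^*,Lf)=z\theta(g^*,f)\qquad\text{for all }f\in V_B.$$
Let $\ell_g(f)\in\kk$ be the coefficient of $q^0$ in $(g^*,f)$. The form $\ell_g$ vanishes on $LV_B$.

By Lemma \ref{lem-interp} we have $\dim N(s_0)\geq K$. Hence there is a non zero $g\in N(s_0)$ such that $\ell_g$ is a multiple of $\ell_0$, possibly zero. Then $\ell_g$ vanishes on $qV_B$. The pairing is perfect, so $g$ contains no negative power of $q$. This means that $g\in V_B$ and contradicts Lemma \ref{lem-inj}.
\end{proof}

\section{Quantum cohomology of ample divisors}\label{sec-div}

In this section we prove Theorem \ref{main2}. Let $W$ be a smooth complex projective variety of dimension $n+1\geq2$, let $H$ be an ample line bundle and let $\iota:X\to W$ be a smooth member of $|dH|$ with $d\geq3$. We write $h$ for $c_1(H)$ and for its restriction to $X$, and $\pt$ for the class of a point of $W$. By the weak and hard Lefschetz theorems, $X$ is connected and there is an orthogonal decomposition
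$$\HH(X)=\iota^*\HH(W)\oplus\Ker\iota_*\qquad\text{with }\Ker\iota_*\subset H^n(X,\C).$$
Classes in the first summand are called \textbf{ambient} and classes in the second are called \textbf{vanishing}.

\subsection{The twisted product}

Let $M_{m,r}$ be the moduli space of genus $0$ stable maps $f:C\to W$ of $H$-degree $r$ with marked points $x_1,\dots,x_m$. The spaces $H^0(C,f^*H^{d})$ form a vector bundle $\cE$ on $M_{m,r}$. Evaluation at $x_j$ is a surjection $\epsilon_j:\cE\to L_j=\ev_j^*H^{d}$. Let $\cE_1=\Ker\epsilon_1$. We write $\eu$ for the top Chern class.

The equation of $X$ gives a section of $\cE$ whose zero locus is the space of stable maps to $X$ of $H$-degree $r$. By \cite{KKP}, the virtual class of this space is the localised top Chern class of the section, applied to $[M_{m,r}]^\vir$.

For $\tau\in q\HH(W)[[q]]$, the \textbf{twisted product} on $\HH(W)[[q]]$ is
$$a\bullet b=\sum_{r,k\geq0}\frac{q^r}{k!}\ev_{1*}\Big(\eu(\cE_1)\,\ev_2^*a\,\ev_3^*b\prod_{j=4}^{k+3}\ev_j^*\tau\cap[M_{k+3,r}]^\vir\Big).$$
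It is commutative and associative with unit $1$, and $\iota^*(a\bullet b)=\iota^*a\star\iota^*b$, where $\star$ is the quantum product of $X$ at $\iota^*\tau$ (see \cite{pandharipande,iritani-periods}). We thus have an orthogonal decomposition $Q=Q^\amb\oplus Q^\van$ in which $Q^\amb$ is a subalgebra. It follows that $Q^\van$ is a $Q^\amb$-module.

\subsection{Products with vanishing classes}

\begin{prop}\label{prop-van}
Let $a\in\HH(W)$ and let $v,v'$ be vanishing classes.

1. We have $\iota^*a\star v=\big(\int_Wa\bullet\pt\big)\,v$.

2. We have $v\star v'\in Q^\amb$.
\end{prop}

We first check that evaluations at distinct points are independent.

\begin{lemma}\label{lem-indep}
Let $J$ be a set of at most three markings. If the points $f(x_j)$, $j\in J$, are pairwise distinct, then $\cE\to\bigoplus_{j\in J}L_j$ is surjective at $f$.
\end{lemma}

\begin{proof}
Fix $j\in J$. The curve $C$ is a tree, and $f^*H^d$ has degree $0$ on contracted components and degree at least $2$ on the others. We construct a section component by component, starting with a non zero value at $x_j$. On a contracted component we extend by a constant. On a non contracted component we keep the value at the point of entry, and we require vanishing at the at most two special points leading to the other markings of $J$. The path from $x_j$ to any other marking of $J$ contains a non contracted component, so the section vanishes at that marking.
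\end{proof}

Call a pair $(Y,G)$ \emph{adapted to $J$} if $Y$ is an integral projective variety with a morphism to $M_{m,r}$, and $G$ is a locally free quotient of $\cE|_Y$ through which $\epsilon_j$ factors for all $j\in J$. Let $[Y,G]$ be the localised top Chern class of the induced section of $G$ \cite[14.1]{fulton}. On the zero locus of this section, the maps $\ev_j$ with $j\in J$ take values in $X$. For $\eta\in H^*(Y,\C)$ and $u_j\in\HH(X)$, we can therefore form
\begin{equation}\label{eq-int}
\int_{[Y,G]}\eta\prod_{j\in J}\ev_j^*u_j.
\end{equation}

\begin{lemma}\label{lem-residual}
1. If $J=\{1,2\}$ and $u_2$ is vanishing, then \eqref{eq-int} is equal to
$$\int_Y\eta\ \eu\big(\Ker(G\to L_1)\big)\,\ev_2^*\iota_*(u_1u_2).$$

2. If $J=\{1,2,3\}$ and $u_1,u_2,u_3$ are vanishing, then \eqref{eq-int} is zero.
\end{lemma}

\begin{proof}
Let $p=|J|$. We begin with a reduction common to both cases. The integrals do not change under birational modifications of $Y$. We may thus assume that $G$ has a locally free quotient $G'$ of rank at most $p-1$ through which $\epsilon_j$ factors for $j<p$. For $p=2$ this quotient is $L_1$. Let $G''=\Ker(G\to G')$. We may also assume that the map $G''\to L_p$ either is zero or has image $L_p(-\Delta)$ for an effective Cartier divisor $\Delta$.

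In the first case $(Y,G')$ is adapted to $J$. Localised top Chern classes are multiplicative in exact sequences, so \eqref{eq-int} equals
\begin{equation}\label{eq-case1}
\int_{[Y,G']}\eta\ \eu(G'')\prod_{j\in J}\ev_j^*u_j.
\end{equation}

In the second case, let $G'''$ be the kernel of $G''\to L_p(-\Delta)$ and let $Z$ be the zero locus of the section of $G'$. On $Z$ the section of $G$ lies in $G''$. Its image in $L_p(-\Delta)$, multiplied by the equation of $\Delta$, is the equation of $\ev_p^{-1}(X)$. In the Chow group of $Z\cap\ev_p^{-1}(X)$ we therefore have
$$[Y,G]=\eu(G''')\cap\big(\ev_p^*X\cdot[Y,G']-\Delta\cdot[Y,G']\big).$$
By the projection formula, the contribution of the first term is an integral over $[Y,G']$ containing the factor $\ev_p^*\iota_*u_p=0$. Write $[\Delta]=\sum_k\mu_k[\Delta_k]$. Each pair $(\Delta_k,G')$ is adapted to $J$, and \eqref{eq-int} equals
\begin{equation}\label{eq-case2}
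-\sum_k\mu_k\int_{[\Delta_k,G']}\eta\ \eu(G''')\prod_{j\in J}\ev_j^*u_j.
\end{equation}

In \eqref{eq-case1} and \eqref{eq-case2}, the $p$ maps $\epsilon_j$ factor through a bundle of rank at most $p-1$. By Lemma \ref{lem-indep} and irreducibility, two of the maps $\ev_j$ coincide on $Y$ in the first case, and on each $\Delta_k$ in the second case.

1. Here $G'=L_1$ and $\ev_1=\ev_2$ on $Y$, respectively on $\Delta_k$. Set $w=\iota_*(u_1u_2)$. By the projection formula, \eqref{eq-case1} is $\int_Y\eta\,\eu(G'')\ev_2^*w$, as claimed, and \eqref{eq-case2} is $-\int_\Delta\eta\,\eu(G''')\ev_2^*w$. We have $dh\cup u_2=\iota^*\iota_*u_2=0$, hence $h\cup w=0$. Since $\eu(G'')=\eu(G''')(d\ev_2^*h-\Delta)$, the second expression is also $\int_Y\eta\,\eu(G'')\ev_2^*w$.

2. We are reduced to adapted pairs on which, after renumbering, $\ev_1=\ev_3$. Apply 1 to the classes $u_1u_3$ and $u_2$. The result is zero because $u_1u_2u_3\in H^{3n}(X,\C)=0$.
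\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-van}]
The class $[M_{m,r}]^\vir$ is a rational combination of push-forwards of integral projective varieties $Y$. Apply Lemma \ref{lem-residual} to the pairs $(Y,\cE)$, with $\eta$ the product of the ambient insertions, and sum over $r$ and over the number of insertions of $\tau$. The first part gives $(\iota^*a\star v,v')=(v,v')\int_Wa\bullet\pt$. Since $\iota^*a\star v\in Q^\van$, this proves 1. The second part shows that $v\star v'$ is orthogonal to $Q^\van$, which proves 2.
\end{proof}

\subsection{Hypergeometric modification}

We now choose $\tau$. For a formal parameter $t\in\HH(W)$, write $*_t$ for the quantum product of $W$ at $t$ and define
$$\Psi(t)a=a+\sum_{(r,k)\neq(0,0)}\frac{q^r}{k!}\ev_{1*}\Big(\frac{\ev_2^*a}{z-\psi_1}\prod_{j=3}^{k+2}\ev_j^*t\cap[M_{k+2,r}]^\vir\Big).$$
This is the derivative of Givental's $J$-function in the direction $a$. Let $D=z\theta+h\cup{}$. For $b\in\HH(W)$ we have the identities of operators
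\begin{equation}\label{eq-fund}
z\partial_b\circ\Psi=\Psi\circ(z\partial_b+b*_t)\qquad\text{and}\qquad D\circ\Psi=\Psi\circ(z\theta+h*_t).
\end{equation}
Define $\Psi^\tw(t)$ by the same formula with an extra factor $\eu(\cE_1)$. It satisfies \eqref{eq-fund} for the twisted product (see \cite{pandharipande,iritani-periods}). Both operators are of the form $\id+O(z^{-1})$. Finally set
$$\Phi\Big(\sum_{r\geq0}a_rq^r\Big)=\sum_{r\geq0}a_rq^r\prod_{l=1}^{dr}(dh+lz).$$

We use the quantum Lefschetz theorem in the following form. It is the non-equivariant limit of \cite[Theorem 2]{CG}, read on tangent spaces to the twisted Lagrangian cone. It requires no assumption on the canonical class.

\begin{thm}[Coates--Givental]\label{thm-CG}
There exist $\tau(t)\in\HH(W)[[q,t]]$ and $R\in\End(\HH(W))[z][[q,t]]$, with $\tau(t)\equiv t$ and $R\equiv\id$ modulo $q$, such that
$$\Phi(\Psi(t)a)=\Psi^\tw(\tau(t))Ra\qquad\text{for all }a\in\HH(W).$$
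\end{thm}

From now on $\tau=\tau(0)$, the product $\bullet$ is taken at $\tau$ and $*=*_0$. We also write $\xi=h+\theta\tau$ and $\nabla=z\theta+\xi\bullet{}$ on $W$. The map $\iota^*$ sends these to the objects with the same names on $X$. For $b\in\HH(W)$, set $\tau_b=\partial_b\tau(t)|_{t=0}$. We have $\tau_b\equiv b$ modulo $q$.

\begin{lemma}\label{lem-phi}
There is a $\C[z]$-linear endomorphism $\varphi$ of $\HH(W)[z][[q]]$ with the following properties, where $\bar\varphi$ is its reduction modulo $z$.

1. We have $\varphi(x)\equiv x$ modulo $q$.

2. We have $\varphi\circ(z\theta+h*{})=\nabla\circ\varphi$.

3. For $m\geq1$, we have $\varphi(q^mx)=\prod_{l=0}^{dm-1}(d\nabla-lz)\,\big(q^m\varphi(x)\big)$.

4. For $b\in\HH(W)$, we have $\bar\varphi(b*x)=\tau_b\bullet\bar\varphi(x)$.
\end{lemma}

\begin{proof}
Set $\varphi_t=\Psi^\tw(\tau(t))^{-1}\circ\Phi\circ\Psi(t)$ and $\varphi=\varphi_0$. The operator $\Phi$ commutes with $D$ and with $\partial_b$. Since $D$ acts on the coefficient of $q^r$ by $h+rz$, we have
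$$\Phi\circ q^m=\prod_{l=0}^{dm-1}(dD-lz)\circ q^m\circ\Phi.$$
By \eqref{eq-fund} and the chain rule, $\Psi^\tw(\tau(t))$ conjugates $D$ to $z\theta+(h+\theta\tau(t))\bullet{}$ and $z\partial_b$ to $z\partial_b+\partial_b\tau(t)\bullet{}$, the products being taken at $\tau(t)$. This gives 2 and 3, and their analogues for all $t$.

By Theorem \ref{thm-CG}, $\varphi_t(a)=Ra$ contains no negative power of $z$ for $a\in\HH(W)$. By 3, $\varphi_t$ then preserves $\HH(W)[z][[q,t]]$, and 1 holds. Finally we have
$$\varphi_t\circ(z\partial_b+b*_t)=(z\partial_b+\partial_b\tau(t)\bullet{})\circ\varphi_t.$$
Setting $z=t=0$ gives 4.
\end{proof}

Modulo $z$, properties 2 and 3 become
\begin{equation}\label{eq-modz}
\bar\varphi(h*x)=\xi\bullet\bar\varphi(x)\qquad\text{and}\qquad\bar\varphi(qx)=q(d\xi)^{\bullet d}\bullet\bar\varphi(x).
\end{equation}

\begin{lemma}\label{lem-pt}
1. If $c\in\HH(W)$ satisfies $h\cup c=0$, then $\xi\bullet c=0$.

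2. The class $\pt$ is a multiple of $\xi\bullet\xi$ for the twisted product.
\end{lemma}

\begin{proof}
1. We can write $h*c=qc'$. Set
$$u=\varphi(c)-d\prod_{l=1}^{d-1}(d\nabla-lz)\,\big(q\varphi(c')\big).$$
By Lemma \ref{lem-phi} we have $\nabla u=\varphi(qc')-\varphi(qc')=0$ and $u\equiv c$ modulo $q$. Thus $D$ kills $\Psi^\tw(\tau)u$. As $h+rz$ is injective for $r\geq1$, we get $\Psi^\tw(\tau)u=c$, so $u=c+O(z^{-1})$. But $u$ has no negative power of $z$. Hence $u=c$ and $\xi\bullet c=\nabla c=0$.

2. Take $c=\pt$ and reduce the equality $u=c$ modulo $z$. We see that $\pt-\bar\varphi(\pt)$ is a multiple of $\xi^{\bullet(d-1)}$. Furthermore $h^{*(n+1)}$ is a non zero multiple of $\pt$ modulo $q$. By \eqref{eq-modz}, $\bar\varphi(\pt)$ lies in the ideal generated by $\xi^{\bullet(n+1)}$ and $\xi^{\bullet d}$. The result follows since $d-1\geq2$ and $n+1\geq2$.
\end{proof}

\subsection{The type of an ample divisor}

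\begin{thm}\label{thm-type}
With a K\"ahler form in the class $h$, the manifold $X$ is of type $\frac1d$.
\end{thm}

\begin{proof}
We check the conditions of Definition \ref{def-type} for the parameter $\iota^*\tau$.

\textbf{Condition (L).} Let $b\in\HH(W)$ have positive degree. Then $b^{*(n+2)}$ is divisible by $q$. By Lemma \ref{lem-phi}.4 and \eqref{eq-modz}, the class $\tau_b^{\bullet(n+2)}\bullet\bar\varphi(1)$ is a multiple of $\xi$. As $\bar\varphi(1)$ is a unit, $\tau_b$ is nilpotent modulo $\xi$. Lemma \ref{lem-phi}.4 also gives $\tau_1=1$. The classes $\tau_b$ span $\HH(W)\otimes F$, so $Q^\amb/(\xi)$ is spanned by $1$ and nilpotent elements. The algebra $Q_0^\amb=Q_0\cap Q^\amb$ is therefore zero or local with residue field $F$.

We claim that $\xi$ is non zero in $Q_0^\amb$. Let $\varepsilon$ be the unit of the generalised kernel of $\xi$ in $(\HH(W)\otimes F,\bullet)$. Suppose that $\iota^*(\xi\bullet\varepsilon)=0$. Applying $\iota_*$ gives $h\cup(\xi\bullet\varepsilon)=0$, so $\xi\bullet\xi\bullet\varepsilon=0$ by Lemma \ref{lem-pt}.1. Then $\pt\bullet\varepsilon=0$ by Lemma \ref{lem-pt}.2. This is impossible, because $\xi\bullet\pt=0$ implies $\pt\bullet\varepsilon=\pt$. The claim follows. Thus $Q_0^\amb$ is local and its maximal ideal $\gm$ is non zero.

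By Proposition \ref{prop-van}.1, the algebra $Q^\amb$ acts on $Q^\van$ by scalars, and $\xi$ acts by $\int_W\xi\bullet\pt=0$. Hence $Q_0=Q_0^\amb\oplus Q^\van$, and $\gm\star Q^\van=0$ since $\gm$ is nilpotent. By Proposition \ref{prop-van}.2, a product of two vanishing classes lies in $Q_0^\amb$. It is killed by $\gm\neq0$, so it is not a unit and belongs to $\gm$. Therefore $\gm\oplus Q^\van$ is a nilpotent ideal of codimension $1$ in $Q_0$.

\textbf{Condition (D).} Let $(a_i)$ be classes on $W$ which restrict to a basis of the ambient cohomology and let $(v_k)$ be a basis of $\Ker\iota_*$. By Lemma \ref{lem-phi}.1, the elements $\iota^*\varphi(a_i)$ and $v_k$ form a basis of $\HH(X)[[q,z]]$. Let $\beta=\frac1d+j$ with $j\geq0$ an integer. We have $\nabla v_k=\xi\star v_k=0$, so $v_k=(\nabla-\beta z)(-v_k/\beta z)$.

Let $a\in\HH(W)$ and $m=j+1$. Since $\beta\notin\Z$, the operator $z\theta+h*{}-\beta z$ is invertible on $\HH(W)[z,z^{-1}][q]/(q^m)$. There are thus an integer $k$ and elements $x,x'\in\HH(W)[z][[q]]$ such that
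$$z^ka=(z\theta+h*{}-\beta z)x+q^mx'.$$
By Lemma \ref{lem-phi} we obtain
$$z^k\varphi(a)=(\nabla-\beta z)\varphi(x)+\prod_{l=0}^{dm-1}(d\nabla-lz)\,\big(q^m\varphi(x')\big).$$
The factor with $l=dj+1$ is $d(\nabla-\beta z)$. Restricting to $X$, we conclude that $\iota^*\varphi(a)\in(\nabla-\beta z)V_B$.
\end{proof}

\section{Applications}

\subsection{Circle actions}

\begin{thm}\label{thm-main}
Let $X\in|dH|$ be as in Section \ref{sec-div}. Let $\omega$ be a symplectic form on $X$ which is deformation equivalent to a K\"ahler form and whose class is a positive multiple of $h$. Then $(X,\omega)$ has no non trivial Hamiltonian circle action.
\end{thm}

\begin{proof}
We may rescale $\omega$ so that $[\omega]=h$. The type only depends on $h$ and on the Gromov-Witten invariants, so $(X,\omega)$ is of type $\frac1d$ by Theorem \ref{thm-type}. Since $\frac1d<\frac12$, Theorem \ref{thm-obstruction} applies.
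\end{proof}

\begin{cor}\label{cor-ci}
Let $G/P$ be a rational homogeneous space, let $H_1,\dots,H_k$ and $H$ be ample line bundles on it and let $d\geq3$. Let $X$ be a smooth complete intersection of divisors in $|H_1|,\dots,|H_k|,|dH|$ with $\dim X\geq2$. Then no non trivial circle action on $X$ preserves a K\"ahler form in the class $c_1(H)|_X$.
\end{cor}

\begin{proof}
The smooth complete intersections of this type form a connected family. By Moser's theorem and Bertini's theorem we may assume that the intersection $W$ of the first $k$ divisors is smooth. By the Lefschetz theorem $H^1(X,\C)=0$, so every symplectic circle action is Hamiltonian. Now apply Theorem \ref{thm-main}.
\end{proof}

\begin{cor}\label{cor-alg}
Let $X$ be as in Section \ref{sec-div} and let $(X',H')$ be a smooth polarised variety deformation equivalent to $(X,H|_X)$. Then every algebraic action of $\C^*$ on $X'$ is trivial.
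\end{cor}

\begin{proof}
A very ample power of $H'$ is linearised, so $S^1\subset\C^*$ acts in a Hamiltonian way for some K\"ahler form in the class $c_1(H')$. By Moser's theorem, $X'$ with this form is symplectomorphic to $X$ with a K\"ahler form in the class $h$. By Theorem \ref{thm-main} the circle acts trivially, and so does $\C^*$.
\end{proof}

\subsection{Examples}

\begin{example}
The following manifolds are uniruled, so the obstruction of \cite{mcduff-uni} does not apply to them. By Corollary \ref{cor-ci}, none has a circle action preserving the Fubini-Study form.

1. Smooth hypersurfaces of degree $d$ in $\Gr(k,m)$, for the Pl\"ucker embedding, with $3\leq d<m$. These are Fano varieties of index $m-d$.

2. Smooth divisors of bidegree $(3,3)$ in $\PP^1\times\PP^m$, for the Segre embedding, with $m\geq3$. These have Picard number $2$ and are not Fano.
\end{example}

\begin{remark}
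The assumption $d\geq3$ is used twice, and quadrics show that it is needed both times. It gives Lemma \ref{lem-pt}.2, hence condition (L). For a quadric of even dimension, $Q_0$ is semisimple of dimension $2$ and (L) fails. It also gives \eqref{eq-res}. For $\alpha=\frac12$ the level $-a$ would satisfy the congruence as well, and the levels of a linear action on a quadric are indeed symmetric.
\end{remark}

\end{document}
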